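\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\hd}[1]{\bigskip\noindent{\sc #1}\ }
\title{\sf The Limit Law of the Wasserstein Statistic\\ for a Multivariate Normal Sample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
{\small\it We prove that the squared Wasserstein distance $W_2^2$ between the standard normal law on $\R^d$ and the empirical measure of $N$ observations from it is asymptotically normal for every $d\ge2$, in contrast with the case $d=1$. The variance of $NW_2^2$ is equivalent to $2\log\log N$, $2\log N$ and $(\log N)^3/24$ for $d=2,3,4$, and has exact order $N^{1-4/d}$ for $d\ge5$. For $d=2,3,4$ the limit is unchanged when the mean and the covariance matrix are estimated. The main tools are a Bahadur type lemma for the optimal transport map and an approximation by a $U$-statistic in cell counts.}
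\end{abstract}

\noindent Mathematics Subject Classification: Primary 62E20, 60F05; Secondary 49Q22, 62H15.\\[2mm]
{\em Keywords and phrases}: Wasserstein distance, test of normality, optimal matching, $U$-statistic.

\subsection*{1. Introduction}

The Wasserstein distance between an empirical measure and a hypothetical law is a natural goodness-of-fit statistic. For the normal law on the line it gives a test of Shapiro--Wilk type, whose null limit is a weighted sum of centered chi-square variables (see \cite{wv}, \cite{bcmr}, \cite{bgu}). Hallin, Mordant and Segers \cite{hms} studied the multivariate test, with critical values found by simulation. For normal samples the mean of $NW_2^2$ has order $(\log N)^2$ if $d=2$ and $N^{1-2/d}$ if $d\ge3$ (see \cite{led}, \cite{tal}, \cite{lz}).

Less is known about the fluctuations when $d\ge2$. The central limit theorem of del Barrio and Loubes \cite{bl} degenerates under the null hypothesis, and the null limit is listed as an open problem in \cite[Section 7, Problem 3]{surv}. The closest results to ours are those of Feng and Mordant \cite{fm} for $d=2,3,4$ and of Feng \cite{feng} for $d\ge5$, who solved the problem for the uniform law on the flat torus.

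Here we solve it for the normal law in every dimension $d\ge2$. We know of no earlier null limit theorem for this statistic with a density of unbounded support and $d\ge2$. The answer differs from what the compact case suggests. On a torus of dimension two or three the Green operator is Hilbert--Schmidt, and the associated quadratic form has bounded variance and a non-normal limit. For a normal sample in these dimensions the variance diverges, it comes from a vanishing fraction of the observations far in the tails, and the limit is normal.

Our approach has an analogue in the treatment of the trimmed mean by Gribkova and Helmers \cite{gh}. Using a Bahadur type lemma, they write a trimmed sum as a sum of Winsorized variables plus a term quadratic in the displacement of the sample quantiles. This gives a $U$-statistic whose quadratic part is built from binomial counts, and which takes the place of the Hoeffding decomposition. Their comparison can be read in terms of transport. On the line the optimal map is $S=F_N^{-1}\circ F$. If $\zeta$ is the Winsorizing function, then $\int(Sx-x)\zeta'(x)\,dF(x)$ is the centered trimmed sum and $\int\zeta\,d(F_N-F)$ is the centered Winsorized sum. We compare the corresponding quantities in $\R^d$, uniformly over a Sobolev ball of functions $\zeta$, again with a quadratic error. The result is a $U$-statistic in the counts of a partition whose outer cells Winsorize the sample at radius about $(2\log N)^{1/2}$.

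Several ideas are borrowed. The linearization of the matching problem by a Poisson equation is due to Caracciolo et al.\ \cite{clps} and Ambrosio, Stra and Trevisan \cite{ast}. Controlling the variance of a remainder through transport potentials goes back to \cite{bl}. For $d\ge5$ we follow the martingale and localization scheme of Kesten and Lee \cite{kl}. The theorems of \cite{fm} and \cite{feng} are not used.

Section 2 states the results. Section 3 contains the Bahadur type lemma. In Section 4 we obtain the $U$-statistic approximation and treat $d\le4$. Section 5 deals with $d\ge5$, and Section 6 with estimated parameters. The estimates for the partition and the Green operator are proved in the Appendix.

\subsection*{2. The main results}

Let $\ga$ be the standard normal law on $\R^d$, $d\ge2$, and $\rho$ its density. Let $X_1,\dots,X_N$ be independent with law $\ga$, and let $\mu_N$ be their empirical measure. Consider
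\[
T_N=NW_2^2(\mu_N,\ga)=N\min_\pi\int|x-y|^2\,\pi(dx,dy),\tag{2.1}
\]
where $\pi$ runs over the couplings of $\ga$ and $\mu_N$. Write $\Phi$ for the standard normal distribution function, and put
\[
V_N=\begin{cases}2\log\log N,&d=2,\\ 2\log N,&d=3,\\ (\log N)^3/24,&d=4.\end{cases}\tag{2.2}
\]

\hd{Theorem 2.1.}{\it Let $d\in\{2,3,4\}$. Then, as $N\to\infty$, $\Var T_N/V_N\to1$ and}
\[
\sup_x\big|P\big(T_N-ET_N\le x\sqrt{V_N}\big)-\Phi(x)\big|\to0.\tag{2.3}
\]

\hd{Remark 2.1.}In the proof, $V_N/2$ appears as the leading term of the Lebesgue integral over $1\le|x|\le r$, where $r^2\sim2\log N$, of
\[
\frac1{\pi|x|^2}\quad(d=2),\qquad\frac1{4\pi|x|}\quad(d=3),\qquad\frac{r^2-|x|^2}{64\pi^2}\quad(d=4).
\]
Thus every fixed ball contributes a vanishing share of the variance.

\medskip
In higher dimensions the bulk of the sample dominates.

\hd{Theorem 2.2.}{\it Let $d\ge5$. Then $N^{4/d-1}\Var T_N$ is bounded away from zero and infinity, and, as $N\to\infty$,}
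\[
\sup_x\big|P\big(T_N-ET_N\le x\sqrt{\Var T_N}\big)-\Phi(x)\big|\to0.\tag{2.4}
\]

To test the composite hypothesis of normality one Studentizes the sample. Let $\bar X$ and $\hat\Sigma$ be the mean and the covariance matrix of $\mu_N$. Let $\hat T_N$ be the statistic (2.1) computed from the points $\hat\Sigma^{-1/2}(X_i-\bar X)$. An invertible affine map of the data changes these points by an orthogonal transformation only. So the law of $\hat T_N$ is the same for every nondegenerate normal population.

\hd{Theorem 2.3.}{\it Let $d\in\{2,3,4\}$. Then, as $N\to\infty$,}
\[
\sup_x\big|P\big(\hat T_N-ET_N\le x\sqrt{V_N}\big)-\Phi(x)\big|\to0.\tag{2.5}
\]

\hd{Remark 2.2.}The centering $ET_N$ depends only on $N$ and $d$; we do not give an expansion for it. For $d\ge5$ we neither prove that $N^{4/d-1}\Var T_N$ converges nor treat $\hat T_N$.

\subsection*{3. Auxiliary results}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d$, and $a\asymp b$ if also $b\lesssim a$. The norm of $L^q(\ga)$ is $\|\cdot\|_q$, and for a random function $\nn f_q=(E\|f\|_q^q)^{1/q}$. Put $B_r=\{|x|\le r\}$.

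Let $A=-\Delta+x\cdot\nabla$, and let
\[
P_tf(x)=\int f\big(e^{-t}x+\sqrt{1-e^{-2t}}\,z\big)\,\ga(dz),\qquad Gf=\int_0^\infty\Big(P_tf-\int f\,d\ga\Big)dt .
\]
The operator $G$ has norm one on $L^2(\ga)$ and inverts $A$ on the subspace $\mathcal H$ of functions with mean zero. A {\it test function} is a polynomial $\zeta$ with $\|A\zeta\|_2\le1$. By Bochner's identity,
\[
\|\nabla\zeta\|_2^2+\|\nabla^2\zeta\|_2^2=\|A\zeta\|_2^2\le1.\tag{3.1}
\]
We identify $f\in\mathcal H$ with the linear functional $\zeta\mapsto\int fA\zeta\,d\ga$, whose supremum over test functions is $\|f\|_2$. Every linear functional bounded on test functions arises in this way.

\medskip
We now define the partitions. Let $r=r_n$ be the radius at which $n\rho=r^d$, so that $r^2\sim2\log n$. Fix $n_0\ge3$ with $r_{n_0}\ge2$, and always assume $n_0\le n\le N$. For $x\in B_r$ put
\[
s(x)=(n\rho(x))^{-1/d}=r^{-1}e^{-(r^2-|x|^2)/(2d)}.\tag{3.2}
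\]
Choose a maximal set of centers in $B_r$ such that $|z-z'|\ge s(z)+s(z')$ for distinct centers $z,z'$. Their Voronoi cells $Q$ partition $\R^d$. Let $z_Q$ be the center of $Q$, let $s_Q=s(z_Q)$, and let $Q(x)$ be the cell containing $x$.

Write $f_Q$ for the mean of $f$ under $\ga(\cdot\mid Q)$ and $\bar x_Q$ for the barycenter of this law. Define the projection $\Pi f(x)=f_{Q(x)}$, and put
\[
\sigma(x)=\begin{cases}s_{Q(x)}^{3/4},&d=2,\\ s_{Q(x)},&d\ge3,\end{cases}\qquad\beta_n=\|\sigma\|_4,\qquad\lambda_n=\sqrt n\,\beta_n^2 .
\]
Lemma A.1 shows that, for $2\le q\le5$,
\begin{gather*}
\ga(Q)\asymp1/n,\qquad\int_Q|x-z_Q|^q\,d\ga\lesssim s_Q^q\,\ga(Q),\qquad s_{Q(x)}\lesssim(n\rho(x))^{-1/d},\tag{3.3}\\
\int_Q|f-f_Q|^2\,d\ga\lesssim s_Q^2\int_Q|\nabla f|^2\,d\ga,\tag{3.4}\\
|\Pi f(x)|\lesssim\sqrt n\,\sigma(x)\,(\|f\|_2+\|\nabla f\|_2),\tag{3.5}\\
\lambda_n^2\asymp(\log n)^{-1/2},\quad1,\quad(\log n)^2,\quad n^{1-4/d}\qquad\text{for }d=2,\ d=3,\ d=4,\ d\ge5.\tag{3.6}
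\end{gather*}

The role of the Winsorized sum is played by
\[
\phi_n=\frac1N\sum_{j=1}^NG_{Q(X_j)},\qquad G_Q=G\big(1_Q/\ga(Q)\big).
\]
Its summands are centered. As a functional, $\phi_n(\zeta)=\int\Pi\zeta\,d\mu_N-\int\zeta\,d\ga$. Let $h_n^2=\sum_Q\ga(Q)\|G_Q\|_2^2$ be the squared Hilbert--Schmidt norm of $G\Pi$, so that $\nn{\phi_n}_2^2=h_n^2/N$. By Lemmas A.2 and A.3,
\begin{gather*}
\nn{\nabla\phi_n}_q\lesssim\|\sigma\|_q\qquad(2\le q\le5),\tag{3.7}\\
h_n^2\sim V_n/2\quad(d\le4),\qquad h_n\lesssim\lambda_n\quad(d\ge5).\tag{3.8}
\end{gather*}
It follows from (3.3) and (3.7) that
\[
b_q=\|\nabla\phi_n\|_q+\Big(\frac1N\sum_j\int|X_j-z|^q\,\ga(dz\mid Q(X_j))\Big)^{1/q}\quad\text{satisfies}\quad Eb_q^q\lesssim\|\sigma\|_q^q.\tag{3.9}
\]

The $X_j$ are almost surely distinct. By Brenier's theorem the optimal map from $\ga$ to $\mu_N$ is $Sx=x+u(x)$, where $u=\nabla\psi$ and $|x|^2/2+\psi(x)$ is a maximum of $N$ affine functions. We take $\psi\in\mathcal H$. Convexity gives, for almost all $x$ and all $z$,
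\[
\psi(z)+\tfrac12|z-Sx|^2\ge\psi(x)+\tfrac12|u(x)|^2.\tag{3.10}
\]

Our first lemma is a second order variant of the Gaussian Lusin--Lipschitz inequality of Ambrosio, Bru\`e and Trevisan \cite{abt}, and is also proved by a semigroup argument.

\hd{Lemma 3.1.}{\it For every test function $\zeta$ there is $g\ge0$ with $\|g\|_2\lesssim1$ such that, for all $x$ and $z$,}
\[
\begin{aligned}
|\nabla\zeta(z)-\nabla\zeta(x)|&\le|z-x|\,(g(x)+g(z)),\\
|\zeta(z)-\zeta(x)-\nabla\zeta(x)\cdot(z-x)|&\le|z-x|^2(g(x)+g(z)).
\end{aligned}\tag{3.11}
\]

\noindent{\sc Proof.} Put $F=|A\zeta|+|\nabla^2\zeta|$ and $g_0=\sup_t(P_tF^{3/2})^{2/3}$. The operator $f\mapsto\sup_tP_t|f|$ is bounded on $L^{4/3}(\ga)$ by Stein's maximal theorem \cite{st}. Hence $\|g_0\|_2\lesssim1$.

Let $t=|z-x|^2$. Differentiating the Gaussian kernel and using H\"older's inequality gives $|\nabla P_\theta f|\lesssim\theta^{-1/2}(P_\theta|f|^{3/2})^{2/3}$. Since $\zeta-P_t\zeta=\int_0^tP_\theta A\zeta\,d\theta$, we get
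\[
|\zeta-P_t\zeta|\le tg_0,\qquad|\nabla\zeta-\nabla P_t\zeta|\lesssim\sqrt t\,g_0 .
\]
Let $y$ lie on the segment $[x,z]$. The density of $P_t(y,\cdot)$ with respect to $P_t(x,\cdot)$ has $L^3$ norm $\exp\{|y-x|^2/(e^{2t}-1)\}\le e^{1/2}$. Therefore $|\nabla^2P_t\zeta(y)|\le P_tF(y)\le e^{1/2}g_0(x)$. Taylor's formula for $P_t\zeta$ now gives (3.11) with $g=Cg_0$. $\Box$

\medskip
The next lemma is our counterpart of Lemma 3.2 in \cite{gh}. It is deterministic. Put
\[
\zeta^Q(x)=\zeta_Q+(\nabla\zeta)_Q\cdot(x-\bar x_Q),\qquad w_q=\|u\|_q+b_q .
\]

\hd{Lemma 3.2.}{\it Let $4\le q\le5$ and $\alpha=2-4/q$. For every test function $\zeta$ and Borel set $\mathcal E$,}
\begin{gather*}
\|\nabla\zeta-(\Pi\nabla\zeta)\circ S\|_{4/3}\lesssim w_4,\tag{3.12}\\
\int_{\mathcal E}|\zeta(x)-\zeta^{Q(Sx)}(x)|\,\ga(dx)\lesssim\ga(\mathcal E)^{1/4-1/q}\,w_q^2,\tag{3.13}\\
\|u\|_{2+2\alpha}^{2+2\alpha}\lesssim b_q^{2+2\alpha}+b_q^2\,\|\psi\|_2^\alpha.\tag{3.14}
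\end{gather*}

\noindent{\sc Proof.} The sample is fixed; expectations and norms in this proof refer to auxiliary randomness. Let $\nu=N^{-1}\sum_j\ga(\cdot\mid Q(X_j))=(1+A\phi_n)\ga$. We join $\ga$ to $\nu$ by a flow, as in \cite{led}. The measures $\nu_t=f_t\ga$, where
\[
f_t=(1-t)^5+\big(1-(1-t)^5\big)\,d\nu/d\ga,\qquad0\le t\le1,
\]
solve the continuity equation with velocity $5(1-t)^4\nabla\phi_n/f_t$. This velocity is square integrable for $\nu_t\,dt$, since $f_t\ge(1-t)^5$. By the superposition principle \cite[Theorem 8.2.1]{ags} there is a random absolutely continuous integral curve $(Y_t)$ of the velocity field with $Y_t\sim\nu_t$. Jensen's inequality and $f_t\ge(1-t)^5$ give, for $F\ge0$ and $1\le p\le5$,
\[
E\Big(\int_0^1F(Y_t)|\dot Y_t|\,dt\Big)^p\le5^p\int_0^1(1-t)^{4p}\!\int F^p|\nabla\phi_n|^pf_t^{1-p}\,d\ga\,dt\le5^p\|F\nabla\phi_n\|_p^p.\tag{3.15}
\]

Draw $x\sim\ga$, then $Y_1\sim\ga(\cdot\mid Q(Sx))$, and then the rest of the curve given $Y_1$. This is possible because $Y_1\sim\nu$. Both $x$ and $z=Y_0$ have law $\ga$. Put
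\begin{gather*}
\ell=|Sx-Y_1|+\int_0^1|\dot Y_t|\,dt,\qquad\Lambda=|u(x)|+\ell,\\
\Omega=\Lambda\,(g(x)+g(z))+\int_0^1|\nabla^2\zeta(Y_t)|\,|\dot Y_t|\,dt .
\end{gather*}
Then $|z-Sx|\le\ell$ and $|z-x|\le\Lambda$. By (3.15), (3.1) and H\"older's inequality, $\|\ell\|_q\le5b_q$, $\|\Lambda\|_q\le5w_q$ and $\|\Omega\|_{4/3}\lesssim w_4$.

Apply (3.11) between $x$ and $z$, and then integrate along the curve. This gives
\[
\sup_t|\nabla\zeta(Y_t)-\nabla\zeta(x)|\le\Omega,\qquad|\zeta(Y_1)-\zeta(x)-\nabla\zeta(x)\cdot(Y_1-x)|\le2\Lambda\Omega .
\]
Take conditional expectations given $x$, and write $Q=Q(Sx)$. The first bound gives $|(\nabla\zeta)_Q-\nabla\zeta(x)|\le E(\Omega\mid x)$, which proves (3.12). Since $|\bar x_Q-x|\le E(\Lambda\mid x)$, the second gives
\[
|\zeta(x)-\zeta^Q(x)|\le2E(\Lambda\Omega\mid x)+E(\Lambda\mid x)\,E(\Omega\mid x),
\]
and (3.13) follows by H\"older's inequality.

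By (3.10), $\psi(z)-\psi(x)\ge(|u(x)|^2-\ell^2)/2$. Put $\vartheta(t)=t|t|^\alpha$. Considering separately the two signs of $\psi(z)-\psi(x)$, we obtain
\[
\vartheta(\psi(z))-\vartheta(\psi(x))\ge c\,(|u(x)|^2-\ell^2)_+^{1+\alpha}-C\ell^2\big(|\psi(z)|^\alpha+|\psi(x)|^\alpha\big).
\]
The left side has mean zero, because $x$ and $z$ have the same law. Since $2/q+\alpha/2=1$ and $2+2\alpha\le q$, H\"older's inequality gives (3.14). $\Box$

\medskip
Let $v_j=N\int_{\{Sx=X_j\}}u\,d\ga$ be the mean displacement of the mass sent to $X_j$, and put $\omega=\nn u_4<\infty$. By Jensen's inequality and symmetry, $E|v_j|^4\le\omega^4$. Define the following random elements of $\mathcal H$:
\begin{gather*}
\xi_j(\zeta)=v_j\cdot\Pi\nabla\zeta(X_j),\qquad\Xi_n(\zeta)=\frac1N\sum_j\xi_j(\zeta)=\int u\cdot(\Pi\nabla\zeta)\circ S\,d\ga,\\
\Theta_n(\zeta)=\frac1N\sum_j(X_j-\bar x_{Q(X_j)})\cdot\Pi\nabla\zeta(X_j),\qquad R_n(\zeta)=\int\big(\zeta(x)-\zeta^{Q(Sx)}(x)\big)\,\ga(dx).
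\end{gather*}
Writing $x-\bar x_Q=(Sx-\bar x_Q)-u(x)$ in the last integral gives the identity
\[
\Xi_n=\phi_n+\Theta_n+R_n.\tag{3.16}
\]

\hd{Corollary 3.1.}{\it We have}
\begin{gather*}
\nn{\Xi_n-\psi}_2\lesssim\omega(\omega+\beta_n),\qquad\nn{\Theta_n}_2^2\lesssim(n/N)\,\beta_n^4,\tag{3.17}\\
N\omega^4+N\nn{\psi-\phi_N}_2^2\lesssim\lambda_N^2+\lambda_Nh_N.\tag{3.18}
\end{gather*}

\noindent{\sc Proof.} As a functional, $\psi(\zeta)=\int u\cdot\nabla\zeta\,d\ga$. So (3.12) gives $\|\Xi_n-\psi\|_2\lesssim\|u\|_4w_4$, and the first bound follows from (3.9). The summands of $\Theta_n$ are independent and centered. By (3.1), (3.5) and (3.3), their mean squared norm is $\lesssim n\beta_n^4$. This proves (3.17).

Now take $n=N$. By (3.13), $\nn{R_N}_2\lesssim\omega^2+\beta_N^2$. With (3.16) and (3.17) this gives $\nn{\psi-\phi_N}_2\lesssim\omega^2+\beta_N^2$. Taking expectations in (3.14) with $q=4$, we find
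\[
\omega^4\lesssim\beta_N^4+\beta_N^2\nn\psi_2\lesssim\beta_N^4+\beta_N^2h_NN^{-1/2}+\beta_N^2\omega^2 .
\]
Young's inequality absorbs the last term, and (3.18) follows. $\Box$

\subsection*{4. Proof of Theorem 2.1}

Use the partition with $n=N$, and let $H(x,y)=(G_{Q(x)})_{Q(y)}$ be the kernel of $\Pi G\Pi$. It is symmetric and has mean zero in each variable. Define
\[
U_N=\frac2N\sum_{1\le j<i\le N}H(X_j,X_i).\tag{4.1}
\]
This is a polynomial of degree two in the numbers of observations in the cells.

\hd{Lemma 4.1.}{\it For every $d\ge2$,}
\[
E(T_N-ET_N-U_N)^2\lesssim\lambda_N^2+\lambda_Nh_N.\tag{4.2}
\]

\noindent{\sc Proof.} The statistic $T_N$ is the minimum of $N\sum_j\int_{\mathcal E_j}|X_j-x|^2\,d\ga$ over partitions of $\R^d$ into sets $\mathcal E_j$ of mass $1/N$. Hence $T_N-\sum_j|X_j|^2$ is a concave Lipschitz function of the sample, and $\nabla_{X_j}T_N=2v_j$ almost everywhere.

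Let $E_i$ denote conditional expectation given $X_1,\dots,X_i$. We have the martingale decomposition $T_N-ET_N=\sum_ia_i(X_i)$, where $a_i\in\mathcal H$ is given by
\[
a_i(x)=E_{i-1}(T_N\mid X_i=x)-E_{i-1}T_N,\qquad\nabla a_i(x)=2E_{i-1}(v_i\mid X_i=x).\tag{4.3}
\]
In particular, $\nn{\nabla a_i}_4\le2\omega$.

Fix $i$, put $m=N-i+1$, and consider the partition with an arbitrary index $n$. For a vector field $F$ define $K_nF\in\mathcal H$ by
\[
K_nF(\zeta)=\int F\cdot(\nabla\zeta-\Pi\nabla\zeta)\,d\ga .
\]
By (3.4) and (3.1), $\|K_nF\|_2\lesssim\|\sigma F\|_2\le\beta_n\|F\|_4$. Since $\int a_iA\zeta\,d\ga=\int\nabla a_i\cdot\nabla\zeta\,d\ga$, formula (4.3) gives $a_i=K_n\nabla a_i+2E_{i-1}\xi_i$. By symmetry, $E_{i-1}\xi_j$ is the same for all $j\ge i$. Therefore
\[
a_i=K_n\nabla a_i+2E_{i-1}(\Xi_n+Z_{i,n}),\qquad Z_{i,n}=\frac1m\sum_{j\ge i}\xi_j-\frac1N\sum_{j=1}^N\xi_j.\tag{4.4}
\]
The $\xi_j$ are exchangeable, so $Z_{i,n}$ is distributed as the error of a sample mean under sampling without replacement. With (3.5) this yields
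\[
\nn{Z_{i,n}}_2^2\le\frac1m\nn{\xi_1}_2^2\lesssim\frac nmE\big(|v_1|^2\sigma(X_1)^2\big)\le\frac nm\,\omega^2\beta_n^2.\tag{4.5}
\]
Choose $n=m\vee n_0$. Then (4.4), (4.5) and (3.17) give
\[
\nn{a_i-2E_{i-1}\psi}_2^2\lesssim\omega^4+\omega^2\beta_{m\vee n_0}^2.\tag{4.6}
\]
By (3.6), $\sum_{m\le N}\beta_{m\vee n_0}^2\lesssim N\beta_N^2$. So the sum of (4.6) over $i$ is $\lesssim N\omega^4+\lambda_N^2$.

Return to the partition with $n=N$. By (3.4) and (3.7),
\[
N\nn{\phi_N-\Pi\phi_N}_2^2\lesssim N\nn{\sigma\nabla\phi_N}_2^2\lesssim\lambda_N^2.\tag{4.7}
\]
The $i$-th martingale difference of $U_N$ is $2(E_{i-1}\Pi\phi_N)(X_i)$. Hence the left side of (4.2) equals $\sum_i\nn{a_i-2E_{i-1}\Pi\phi_N}_2^2$. The lemma follows from (4.6), (4.7) and (3.18). $\Box$

\hd{Proof of Theorem 2.1.}For $d\le4$, (3.6) and (3.8) show that the bound in (4.2) is $o(V_N)$. It therefore suffices to study $U_N$. Write $H_{ij}=H(X_i,X_j)$. By (4.7),
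\[
EH_{12}^2=N\nn{\Pi\phi_N}_2^2=h_N^2+O(\lambda_N^2),\qquad\Var U_N=2(1-N^{-1})EH_{12}^2\sim V_N .
\]
By de Jong's theorem \cite[Proposition 3.2]{dj}, $U_N/\sqrt{\Var U_N}$ is asymptotically standard normal provided that
\[
N^{-2}EH_{12}^4,\qquad N^{-1}EH_{12}^2H_{13}^2,\qquad EH_{12}H_{23}H_{34}H_{41}
\]
are all $o(V_N^2)$. Since $G$ has norm one and $\ga(Q)\asymp1/N$, we have $|H|\lesssim N$ and $\sup_x\|H(x,\cdot)\|_2^2\lesssim N$. So the first two quantities are $O(V_N)$. The third is $\tr(\Pi G\Pi)^4\le\tr(\Pi G\Pi)^2=O(V_N)$. As $V_N\to\infty$, the theorem follows. $\Box$

\subsection*{5. Proof of Theorem 2.2}

In this section $d\ge5$ and $\ep=N^{-1/d}$. By (3.3), $\|\sigma\|_{9/2}\lesssim n^{-1/d}$. Apply first (3.18), and then (3.14) with $n=N$ and $q=9/2$. We obtain
\[
\nn\psi_2\lesssim\ep^2,\qquad\nn u_{q_0}\lesssim\ep,\qquad q_0=38/9>4.\tag{5.1}
\]

Divide $\R^d$ into a grid of cubes of side $M\ep$, and let $D(x)$ be the cube containing $x$. Call a random field {\it local} if its value at $x$ is a measurable function of $x$ and of the set of observations in $D(x)$. Let $\mathbf P=P\otimes\ga$ be the joint law of the sample and an independent point $x$. The following lemma is a finite sample relative of the uniqueness theorem of Huesmann and Sturm \cite{hs}.

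\hd{Lemma 5.1.}{\it There are local maps $\tilde S$ such that}
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\mathbf P\big(Sx\ne\tilde Sx\ \text{ or }\ Sx\notin D(x)\big)=0.\tag{5.2}
\]

\noindent{\sc Proof.} All limits are taken in the order shown in (5.2). For an observation $y$ put
\[
w(y)=\min_z\big(\psi(z)+\tfrac12|z-y|^2\big),\qquad e(x,y)=\psi(x)+\tfrac12|x-y|^2-w(y)\ge0 .
\]
By (3.10), $e(x,Sx)=0$. For each cube $D$, take a conditionally independent copy of the sample given the observations in $D$. Mark its objects with a superscript $D$. On the observations in $D$ define $k=w-w^D$. If $Sx$ and $S^Dx$ both lie in $D$, then
\[
k(Sx)=(\psi-\psi^D)(x)+e^D(x,Sx),\qquad k(S^Dx)=(\psi-\psi^D)(x)-e(x,S^Dx).\tag{5.3}
\]

Let $\vartheta=\arctan(k/\ep^2)$ on the observations in $D$, and $\vartheta=0$ outside $D$. Put
\[
\chi_D(x)=\min\Big\{1,\frac{\operatorname{dist}(x,D^c)}{\sqrt M\ep}\Big\},\qquad\chi_D^*(x)=\min\{\chi_D(Sx),\chi_D(S^Dx)\}.
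\]
The two empirical measures agree on $D$, so $\int(\chi_D\vartheta)\circ S\,d\ga=\int(\chi_D\vartheta)\circ S^D\,d\ga$. Consequently
\[
\int\chi_D^*\,(\vartheta\circ S-\vartheta\circ S^D)\,d\ga\le\frac\pi2\int|\chi_D\circ S-\chi_D\circ S^D|\,d\ga.\tag{5.4}
\]
The integrand on the left is nonnegative by (5.3). We have $\sum_D|\chi_D(Sx)-\chi_D(x)|\le2|u(x)|/(\sqrt M\ep)$, and $S^D$ has the law of $S$. So the expectations of the right sides of (5.4) sum to $O(M^{-1/2})$.

From now on take $D=D(x)$. By (5.1), the variables $u(x)/\ep$, $u^D(x)/\ep$ and $(\psi-\psi^D)(x)/\ep^2$ are tight under $\mathbf P$. The points within $2\sqrt M\ep$ of the boundary of their cube have $\ga$-measure tending to zero. Thus $\mathbf P(\chi_D^*(x)=1)\to1$, and in particular $Sx$ and $S^Dx$ lie in $D$ with probability tending to one. By (5.4), $\vartheta(Sx)-\vartheta(S^Dx)\to0$ in probability. With (5.3) and tightness this gives
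\[
e(x,S^Dx)/\ep^2\to0\quad\text{in probability.}\tag{5.5}
\]

On the set $\{Sx=X_j\}$, the function $e(x,X_l)$ is affine in $x$ with gradient $X_j-X_l$. Hence the part of this set where $|u|\le L\ep$ and $e(x,X_l)\le\delta\ep^2$ lies in a slab, and has $\ga$-measure $\lesssim(L\ep)^{d-1}\delta\ep^2/|X_j-X_l|$. Sum over the pairs $j\ne l$ with $|X_j-X_l|\le L\ep$. Since $\rho$ is bounded, the expectation of the sum is
\[
\lesssim N^2(L\ep)^{2d-2}\delta\ep^2=L^{2d-2}\delta .
\]
Taking $L$ large and then $\delta$ small, we conclude from (5.5) that $\mathbf P(Sx\ne S^Dx)\to0$.

Consider the conditional law of $Sx$ given the observations in $D(x)$. Let $\tilde Sx$ be its atom of mass greater than $1/2$ if there is one, and $\tilde Sx=x$ otherwise. By conditional independence, $\mathbf P(Sx\ne\tilde Sx)\le2\mathbf P(Sx\ne S^Dx)$. This proves (5.2). $\Box$

\medskip
We next show that the conditional variances $\|a_i\|_2^2$ of the martingale differences are asymptotically deterministic.

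\hd{Lemma 5.2.}{\it Fix $\kappa>0$. Uniformly in $i\le(1-\kappa)N$,}
\[
E\big|\,\|a_i\|_2^2-E\|a_i\|_2^2\,\big|=o(\ep^4).\tag{5.6}
\]

\noindent{\sc Proof.} Let $0<\eta<1$. We first construct, for large $N$, a nonrandom linear operator $\mathcal K$ and a Hilbert space valued local field $W$, depending only on $X_1,\dots,X_{i-1}$, such that
\[
\nn{a_i-\ep^2\mathcal KW}_2\le\eta\ep^2,\qquad\sup|W|\le C,\qquad\|\mathcal K\|_{L^2(\ga)\to\mathcal H}\le C.\tag{5.7}
\]
Here $C$ may depend on $\eta$ and $\kappa$, but not on $N$ or $i$. We choose three parameters $\delta$, $L$ and $M$, in this order.

Take $n=\lfloor\delta N\rfloor$ in (4.4) and (3.16). By (3.8), (3.17) and (4.5),
\[
\nn{\phi_n}_2^2+\nn{\Theta_n}_2^2+\nn{Z_{i,n}}_2^2\lesssim\big(\delta^{1-4/d}+\kappa^{-1}\delta^{1-2/d}\big)\ep^4 .
\]
Fix $\delta$ so small that $a_i$ differs from $K_n\nabla a_i+2E_{i-1}R_n$ by at most $\eta\ep^2/3$ in the norm $\nn\cdot_2$.

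Let $v_j^L$ and $R^L$ be defined like $v_j$ and $R_n$, but with the set
\[
\mathcal E=\{x:\ |x|>L\ \text{ or }\ |u(x)|>L\ep\}
\]
removed from the integrals. As $L\to\infty$, $E\ga(\mathcal E)\to0$ uniformly in $N$. By (5.1), (3.13) with $q=q_0$, and H\"older's inequality,
\[
E|v_i-v_i^L|^4+\nn{R_n-R^L}_2^2\le C_\delta\,\ep^4\big(E\ga(\mathcal E)^{1/2}\big)^{1-4/q_0}.
\]
Recall that $\|K_nF\|_2\le C_\delta\,\ep\|F\|_4$. Fix $L$ so large that replacing $v_i$ by $v_i^L$ in (4.3), and $R_n$ by $R^L$, costs at most another $\eta\ep^2/3$.

Define a field with values in $\ell^2$ by $J(x)=\big(1\{Sx\in Q,\ |Sx-x|\le L\ep\}\big)_Q$. Then $R^L=K'J$, where
\[
K'J(\zeta)=\int_{B_L}\ \sum_{Q:\,\operatorname{dist}(x,Q)\le L\ep}J_Q(x)\,(\zeta-\zeta^Q)(x)\,\ga(dx).
\]
We claim that $\|K'\|\le C\ep^2$. By the proof of Lemma A.1, for large $N$ each cell occurring here has diameter at most $C\ep$ and contains a ball of radius $\ep/C$. Its $L\ep$-neighborhood lies in a ball $B^Q$ of radius $C\ep$, and these balls have bounded overlap. The function $\zeta-\zeta^Q$ and its gradient have mean zero on $Q$, and $\ga(B^Q)\le C\ga(Q)$. Two applications of Poincar\'e's inequality on $B^Q$ give
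\[
\int_{B^Q}|\zeta-\zeta^Q|^2\,d\ga\le C\ep^4\int_{B^Q}|\nabla^2\zeta|^2\,d\ga .
\]
Summing over $Q$ proves the claim, with a constant that does not depend on $M$.

Let $\tilde J$ be defined like $J$ with $\tilde S$ in place of $S$, and put
\[
\tilde v_j=N\int_{D(X_j)\cap B_L}1\{\tilde Sx=X_j,\ |X_j-x|\le L\ep\}\,(X_j-x)\,\ga(dx).
\]
If $p$ denotes the probability in (5.2), then $\nn{J-\tilde J}_2^2\le2p$. Averaging over $j$ shows that $E|v_j^L-\tilde v_j|\le2L\ep p$. Both $|v_j^L|$ and $|\tilde v_j|$ are $\lesssim L^{d+1}\ep$, so $E|v_j^L-\tilde v_j|^4\le C_L\ep^4p$. By Lemma 5.1 we can therefore fix $M$ so that passing to $\tilde J$ and $\tilde v_i$ costs at most $\eta\ep^2/3$.

The field $\tilde F(x)=2E_{i-1}(\tilde v_i\mid X_i=x)$ is local and vanishes outside $B_{L+1}$. On fields supported in that ball, $K_n$ has norm at most $C\ep$. Hence (5.7) holds with
\[
W=(\tilde F/\ep,\ 2E_{i-1}\tilde J),\qquad\mathcal K(F,J)=\ep^{-1}K_n(1_{B_{L+1}}F)+\ep^{-2}K'J .
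\]

It remains to show that $\Psi=\|\mathcal KW\|_2^2$ is concentrated. For $j<i$, let $W^j$ and $\Psi^j$ be obtained by deleting $X_j$ from the set of observations. The field $W-W^j$ is bounded and supported in $D(X_j)$, and every cube has $\ga$-measure at most $C/N$. Hence
\[
(\Psi-\Psi^j)^2\le\frac CN\int_{D(X_j)}|\mathcal K^*\mathcal KW^j|^2\,d\ga+\frac C{N^2}.
\]
Since $X_j$ is independent of $W^j$, the right side has expectation at most $C/N^2$. The Efron--Stein inequality gives $\Var\Psi\le C/N$.

By (4.6) and (5.1), $\nn{a_i}_2\le C_\kappa\ep^2$, with $C_\kappa$ independent of $\eta$. So (5.7) implies $E|\,\|a_i\|_2^2-\ep^4\Psi|\le(2C_\kappa+1)\eta\ep^4$. As $\eta$ is arbitrary, (5.6) follows. $\Box$

\hd{Proof of Theorem 2.2.}By (4.6) and (5.1),
\[
E\|a_i\|_2^2\lesssim\ep^4\Big(\frac N{N-i+1}\Big)^{2/d},\tag{5.8}
\]
so $\Var T_N\lesssim N\ep^4$. For the lower bound, use Gaussian integration by parts and the identity $2Sx\cdot u(x)=|Sx|^2-|x|^2+|u(x)|^2$:
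\[
\operatorname{Cov}\Big(T_N,\sum_j|X_j|^2\Big)=2E\sum_jX_j\cdot v_j=2NE\int Sx\cdot u(x)\,\ga(dx)=ET_N .
\]
Thus $\Var T_N\ge(ET_N)^2/(2dN)$. For small $c$, any $N$ balls of radius $c\ep$ have total $\ga$-measure at most $1/2$, so $T_N\gtrsim N\ep^2$. Therefore $\Var T_N\asymp N\ep^4=N^{1-4/d}$.

By (5.8), the indices $i>(1-\kappa)N$ contribute $O(\kappa^{1-2/d})N\ep^4$ to $\sum_iE\|a_i\|_2^2$. Together with Lemma 5.2, this shows that $\sum_i\|a_i\|_2^2/\Var T_N\to1$ in probability. The Gaussian Poincar\'e inequality in $L^4$ gives $Ea_i(X_i)^4\lesssim\nn{\nabla a_i}_4^4\lesssim\ep^4$, whence
\[
(\Var T_N)^{-2}\sum_iEa_i(X_i)^4\lesssim N^{4/d-1}\to0 .
\]
These are the conditional variance condition and Lyapunov's condition of the martingale central limit theorem \cite[Corollary 3.1]{hh}. This proves (2.4). $\Box$

\subsection*{6. Proof of Theorem 2.3}

The effect of Studentizing is controlled by an elementary inequality.

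\hd{Lemma 6.1.}{\it Let $\mu$ be a law with second moment matrix $\Sigma$, let $B$ be a symmetric matrix, and let $\mu'$ be the image of $\mu$ under $I+B$. Then}
\[
W_2^2(\mu',\ga)\le(1+\|B\|)\,W_2^2(\mu,\ga)+\tr B(\Sigma-I)+\tr B^2\Sigma.\tag{6.1}
\]

\noindent{\sc Proof.} Let $(x,y)$ be an optimal coupling of $\ga$ and $\mu$, and take expectations in
\[
|y+By-x|^2=|y-x|^2+(y-x)\cdot B(y-x)+y\cdot By-x\cdot Bx+|By|^2.\quad\Box
\]

\noindent{\sc Proof of Theorem 2.3.} Centering the sample decreases $T_N$ by $N|\bar X|^2=O_P(1)$. Apply (6.1) to the centered sample with $I+B=\hat\Sigma^{-1/2}$, and to the Studentized sample with $I+B=\hat\Sigma^{1/2}$. Since $\hat\Sigma-I=O_P(N^{-1/2})$, we obtain
\[
\hat T_N-T_N=O_P\big(1+N^{-1/2}T_N\big).
\]
By (3.18), $N^{-1/2}ET_N\le(N\omega^4)^{1/2}=o(\sqrt{V_N})$. So (2.5) follows from (2.3). $\Box$

\subsection*{Appendix}

We prove here the estimates (3.3)--(3.8), none of which involves the optimal map.

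\hd{Lemma A.1.}{\it Relations {\rm(3.3)--(3.6)} hold. Moreover, $s(x)\asymp s_Q$ and $|x-z_Q|\lesssim s_Q$ on $Q\cap B_r$, a cell that leaves $B_r$ has $s_Q\asymp1/r$, and}
\[
\rho(x)\lesssim\rho(z_Q)\,e^{-c|x-z_Q|/s_Q},\qquad x\in Q.\tag{A.1}
\]

\noindent{\sc Proof.} On $B_r$ we have $s\le1/r$, and both $\rho$ and $s$ change by bounded factors over distances $2/r$. By maximality, each $x\in B_r$ has a center $z$ with $|x-z|<s(x)+s(z)\le2/r$. This gives all the assertions about $Q\cap B_r$.

A cell that leaves $B_r$ meets $\partial B_r$ by convexity, so $s_Q\asymp1/r$. A point $x$ of this cell outside $B_r$ satisfies $|x-z_Q|\le|x|-r+2/r$ and $\rho(x)\lesssim\rho(z_Q)e^{-r(|x|-r)}$. This proves (A.1).

Each cell contains the ball of radius $s_Q/2$ about $z_Q$, and $n\rho(z_Q)s_Q^d=1$. With (A.1) this gives (3.3). Every log-concave law $\nu$ satisfies $\Var_\nu f\le C\int|x-z|^2\,d\nu\int|\nabla f|^2\,d\nu$ for each point $z$ (see \cite{bob}). Taking $\nu=\ga(\cdot\mid Q)$ gives (3.4).

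For $\tilde f=f\sqrt\rho$, integration by parts yields
\[
\int|\nabla\tilde f|^2\,dx=\int\big(|\nabla f|^2+(d/2-|x|^2/4)f^2\big)\,d\ga .
\]
Put $p=2d/(d-2)$ if $d\ge3$ and $p=8$ if $d=2$. By Sobolev's inequality, $\|\tilde f\|_{L^p(dx)}\lesssim\|f\|_2+\|\nabla f\|_2$. H\"older's inequality and (A.1) give
\[
|f_Q|\lesssim n\,\rho(z_Q)^{1/2}s_Q^{d-d/p}\,\|\tilde f\|_{L^p(dx)}=\sqrt n\,s_Q^{d/2-d/p}\,\|\tilde f\|_{L^p(dx)},
\]
which is (3.5).

Finally, $Q\cap B_r$ has volume $\asymp s_Q^d$, so $\lambda_n^2\asymp\int_{B_r}\sigma^4s^{-d}\,dx$. For $d=2,3$ this is $\asymp\int_{B_r}s\,dx\asymp r^{d-3}$. For $d=4$ it is $\asymp r^4$, and for $d\ge5$ it is $\asymp n^{1-4/d}$. $\Box$

\hd{Lemma A.2.}{\it Relation {\rm(3.7)} holds.}

\medskip\noindent{\sc Proof.} Put $\tau=\min(t,1)$, and let $p_t(x,y)$ be the kernel of $P_t$ with respect to $\ga$. The formula for $P_t$ gives
\begin{gather*}
|\nabla P_tf|^2\le(e^{2t}-1)^{-1}P_t(f^2),\qquad p_t(x,y)\le(1-e^{-2t})^{-d/2}e^{|x|^2/2},\\
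\nabla P_t=e^{-t/2}P_{t/2}\nabla P_{t/2},\qquad P_{t/2}\big(e^{|\cdot|^2/4}\big)(x)\le2^{d/2}e^{|x|^2/4-(1-e^{-t})|x|^2/8}.
\end{gather*}
Combining these relations, we get
\[
|\nabla P_tf(x)|\lesssim e^{-t}\tau^{-1/2}\min\big\{\|f\|_\infty,\ \tau^{-d/4}\rho(x)^{-1/2}e^{-c\tau|x|^2}\|f\|_2\big\}.\tag{A.2}
\]
We also note that for $x\in B_r$ and $s=s(x)$,
\[
s^{d/2}\int_{s^2}^\infty e^{-t}\tau^{-1/2-d/4}\,dt\lesssim\sigma(x).\tag{A.3}
\]

Let $\Gamma(x)$ be the supremum of $n^{-1/2}|\nabla Gf(x)|$ over all $f=\Pi f$ with $\|f\|_2\le1$. Such functions satisfy $\|f\|_\infty\lesssim\sqrt n$. For $x\in B_r$, integrate (A.2) in $t$, splitting at $t=s(x)^2$. By (A.3), $\Gamma(x)\lesssim\sigma(x)$.

For $x\notin B_r$ put $y=|x|^2-r^2$, so that $(n\rho(x))^{-1/2}=r^{-d/2}e^{y/4}$. Let $t_0=C(1+y)/r^2$ with $C$ large. If $t_0\le1$ and $t\ge t_0$, the second entry of the minimum in (A.2) is at most $\sqrt n\,e^{-c\tau r^2/2}$. Splitting at $t_0$ gives $\Gamma(x)\lesssim(1+y)^{1/2}/r$. If $t_0>1$, the first entry alone gives the same bound. Under $\ga(\cdot\mid B_r^c)$ the moments of $y$ are bounded uniformly in $r$. Hence $\|\Gamma\|_q\lesssim\|\sigma\|_q$.

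The functions $1_Q/\sqrt{\ga(Q)}$ are orthonormal. Therefore
\[
\sum_Q\ga(Q)|\nabla G_Q(x)|^2\le dn\,\Gamma(x)^2,\qquad\max_Q|\nabla G_Q(x)|\lesssim n\,\Gamma(x).
\]
Since $n\le N$, Rosenthal's inequality gives $E|\nabla\phi_n(x)|^q\lesssim\Gamma(x)^q$. Integration in $x$ proves (3.7). $\Box$

\hd{Lemma A.3.}{\it Relation {\rm(3.8)} holds.}

\medskip\noindent{\sc Proof.} Let $x\in Q\cap B_r$ and $s=s(x)$. On $L^2(\ga)$ the functional $f\mapsto(Gf)_Q$ has norm $\|G_Q\|_2$. By the spectral theorem, the functional $f\mapsto P_{s^2}Gf(x)$ has squared norm
\[
k(x)=\int_{2s^2}^\infty(t-2s^2)\big(p_t(x,x)-1\big)\,dt .
\]
We compare the two functionals. Let $\|f\|_2\le1$. Since $\|Gf-P_{s^2}Gf\|_2\le s^2$, the means of $Gf$ and $P_{s^2}Gf$ on $Q$ differ by $O(\sqrt n\,s^2)$. By (A.2) and (A.3),
\[
|\nabla P_{s^2}Gf(y)|\lesssim s^{-d/2}\sigma(x)\rho(y)^{-1/2}\quad\text{for all }y .
\]
On a segment, $\rho$ is smallest at an endpoint. So integration along segments and (A.1) give $|(P_{s^2}Gf)_Q-P_{s^2}Gf(x)|\lesssim\sqrt n\,s\,\sigma(x)$. Thus
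\[
\big|\,\|G_Q\|_2-k(x)^{1/2}\big|\lesssim\sqrt n\,\sigma(x)^2.\tag{A.4}
\]

The diagonal of the kernel is given by
\[
\rho(x)p_t(x,x)=\big(2\pi(1-e^{-2t})\big)^{-d/2}\exp\big\{-\tfrac12|x|^2\tanh(t/2)\big\}.\tag{A.5}
\]
Also $p_t(x,x)\ge1$, and $p_t(x,x)-1\le e^{1-t}p_1(x,x)$ for $t\ge1$. For $|x|=r$ these relations give $\rho(x)k(x)\lesssim r^{d-4}$, that is, $k(x)\lesssim nr^{-4}$. By (A.4), $\|G_Q\|_2\lesssim\sqrt n\,\sigma^2$ on the cells that leave $B_r$. The triangle inequality in $L^2(\ga)$ now yields
\[
h_n=\Big(\int_{B_r}k\,d\ga\Big)^{1/2}+O(\lambda_n).\tag{A.6}
\]

Fix a small $\eta>0$. Since $\int(p_t(x,x)-1)\,d\ga=(1-e^{-t})^{-d}-1$, we have for large $n$
\[
\int_{B_r}k\,d\ga=\int_{B_r}I(x)\,dx+O_\eta(1),\qquad I(x)=\int_{2s^2}^\eta(t-2s^2)\,\rho(x)p_t(x,x)\,dt .
\]
For $t\le\eta$, (A.5) gives
\[
(4\pi t)^{-d/2}e^{-t|x|^2/4}\le\rho(x)p_t(x,x)\le(1+C\eta)(4\pi t)^{-d/2}e^{-(1-C\eta)t|x|^2/4}.
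\]

Let $d=2$ or $3$. Then
\[
\int_0^\infty t(4\pi t)^{-d/2}e^{-t|x|^2/4}\,dt=c_d|x|^{d-4},\qquad c_2=\frac1\pi,\quad c_3=\frac1{4\pi}.
\]
So $I$ is bounded, and $I(x)\le(1+C\eta)c_d|x|^{d-4}$. Conversely, $I(x)\ge(1-o(1))c_d|x|^{d-4}$ when $|x|\to\infty$ and $s(x)|x|\to0$. By (3.2), the latter condition holds uniformly on $B_{r-1}$. Integrating and letting $\eta\to0$, we find
\[
\int_{B_r}k\,d\ga\sim2\log r\sim\log\log n\quad(d=2),\qquad\int_{B_r}k\,d\ga\sim\frac{r^2}2\sim\log n\quad(d=3).
\]

For $d=4$ the same two bounds and (3.2) give, uniformly on $B_r$,
\[
I(x)=\frac{1+O(\eta)}{16\pi^2}\log\frac1{s^2}+O(\log r)=(1+O(\eta))\,\frac{r^2-|x|^2}{64\pi^2}+O(\log r).
\]
Hence $\int_{B_r}k\,d\ga\sim r^6/384\sim(\log n)^3/48$.

For $d\ge5$ we have $I\lesssim s^{4-d}$, so $\int_{B_r}k\,d\ga\lesssim n^{1-4/d}$. In every case (3.8) follows from (A.6) and (3.6). $\Box$

\end{document}
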